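\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Bry}{\mathrm{Bry}^3}
\newcommand{\NN}{\mathcal N}
\newcommand{\n}{\nabla}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title[Steady Ricci $4$-solitons dimension reduce]{Four-dimensional steady gradient Ricci soliton singularity models dimension reduce}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every four-dimensional steady gradient Ricci soliton singularity model which is not Ricci flat dimension reduces to $3$-manifolds. This was conjectured by Chow, Deng and Ma. No sign condition is placed on the curvature, and the potential need not be proper. The main step is a rigidity theorem: a noncollapsed steady soliton with bounded curvature that is exponentially asymptotic to the product of the Bryant $3$-soliton and a line is isometric to that product.
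\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Type II singularity of the Ricci flow may be modelled on a steady gradient Ricci soliton. In dimension three such a model has nonnegative curvature, and it is the Bryant soliton $\Bry$ \cite{Br2}. In dimension four no sign is available, and a first task is to understand the geometry of the model at infinity.

We write a complete steady gradient Ricci soliton as $(M,g,f)$, with $\Ric=\n^2f$. If it is not Ricci flat, then $R>0$ \cite{Ch}, and we normalize it by $R+|\n f|^2=1$. Its Ricci flow is $g(t)=\phi_t^*g$, where $\phi_t$ is the flow of $-\n f$. We put $L=\Delta+\n_{\n f}$ and $\dv_fV=\dv V+V\cdot\n f$. Then $Lf=1$, $LR=-2|\Ric|^2$ and $\dv_f\Ric=0$. The following terms come from \cite{CDM}.

\begin{defi}
For $p_i\to\infty$ in $M^4$ let $K_i=|\Rm|(p_i)$. A \textbf{dimension reduction} is a complete three-dimensional ancient flow $N$ with bounded curvature such that $(M,K_ig(K_i^{-1}t),p_i)\to N\times\R$ for some $p_i\to\infty$. In this case $M$ \textbf{weakly dimension reduces} to $N$. If every $p_i\to\infty$ has a subsequence with such a limit, $M$ \textbf{dimension reduces to $3$-manifolds}. If in addition $N$ is always the same, $M$ \textbf{strongly dimension reduces} to $N$.
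\end{defi}

Chow, Deng and Ma \cite[Theorem 1.3]{CDM} showed that a soliton which dimension reduces to $3$-manifolds reduces either strongly to a space form $\Sp^3/\Gamma$ or weakly to $\Bry$. They obtained the same alternative for non-Ricci-flat singularity models with $\Ric\ge0$ outside a compact set \cite[Theorem 1.5]{CDM}. They conjectured that singularity models always dimension reduce \cite[Conjecture 1.14]{CDM}; the Ricci flat ALE spaces must of course be set aside. We prove this conjecture.

Call a four-dimensional steady gradient soliton \textbf{admissible} if it is oriented, is not Ricci flat, has bounded curvature, and has pointed Nash entropy uniformly bounded below.

\begin{theo}\label{main}
Every admissible soliton dimension reduces to $3$-manifolds. Exactly one of the following holds:

(1) it strongly dimension reduces to $\Sp^3/\Gamma$;

(2) it weakly dimension reduces to $\Bry$, and every dimension reduction is $\Bry$, $\Sp^2\times\R$ or $(\Sp^2\times\R)/\mathbb Z_2$.
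\end{theo}

As in \cite{CDM}, a singularity model is a nonflat smooth blow-up limit of a finite time Ricci flow on a closed oriented manifold.

\begin{cor}\label{models}
A four-dimensional steady gradient Ricci soliton singularity model is either a Ricci flat ALE space or satisfies the conclusion of Theorem \ref{main}.
\end{cor}

We also describe the solitons whose curvature does not decay.

\begin{theo}\label{nodecay}
Let $M$ be admissible, and suppose that $p_i\to\infty$ and $\inf_i R(p_i)>0$. Then every pointed limit of $(M,g,p_i)$ is $\Bry\times\R$, up to scaling. If $M$ does not weakly dimension reduce to $(\Sp^2\times\R)/\mathbb Z_2$, then $M$ itself is $\Bry\times\R$, up to scaling.
\end{theo}

Several cases were known. Bamler, Chow, Deng, Ma and Zhang \cite{BCDMZ} classified the tangent flows at infinity, and proved dimension reduction when the tangent flow is $(\Sp^3/\Gamma)\times\R$. Chan, Ma and Zhang \cite{CMZ} proved it when the sectional curvature is nonnegative, and Zhao and Zhu \cite{ZZ} when $\Rm\ge0$ outside a compact set. The noncollapsed solitons with nonnegative sectional curvature have now been classified by Deng \cite{De}; see also Fang \cite{Fa}. Without a curvature sign, Chan and Lai \cite{CL} used the positive mass theorem to prove that a steady soliton asymptotic to $\Sp^{n-1}\times\R$ is the Bryant soliton.

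The closest work is that of Bamler and Lai \cite{BL}, on which we rely. They show that an ancient flow asymptotic to $\Sp^2\times\R^2$, other than the cylinder, has a dominant linear or quadratic mode. In the linear case it is exponentially asymptotic to $\Bry\times\R$ away from the line of tips. They identify such a flow with $\Bry\times\R$ when $\Rm\ge0$, and they point out that the lack of a comparison principle prevents this in general. For steady solitons we remove the curvature assumption.

\begin{theo}\label{rigid}
An admissible soliton with dominant linear mode, that is, one satisfying alternative \textup{(L)} of Theorem \ref{BL}, is $\Bry\times\R$ up to scaling.
\end{theo}

Here are the ideas. Where $R$ is small, $\n f$ is almost parallel, and Perelman's three-dimensional arguments \cite{Pe} can be adapted. If $R$ does not decay, we compare necks that start far apart, and this excludes the quadratic mode for any limit at infinity. What remains is Theorem \ref{rigid}, where nothing is known about the geometry near the line of tips. We extend the coordinate of the line to a function $\zeta$ with $L\zeta=b$ constant, and we show that $\n^2\zeta=0$. For $b\neq0$ this follows from an integral identity. For $b=0$ we prove two opposite inequalities. The first is a lower bound for the area of the fibres of $(f,\zeta)$. It uses the harmonic map heat flow of distance nonincreasing maps, as in Lee--Tam \cite{LT} and Lee--Wan \cite{LW}. The second is a divergence inequality for the pair $(f,\zeta)$. It extends the Robinson-type identity that Brendle \cite{Br1} found in dimension three.

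We do not classify the solitons in Theorem \ref{main}(2) whose curvature decays. Nor do we decide whether the hypothesis on the $\mathbb Z_2$-quotient in Theorem \ref{nodecay} can be dropped.

Section \ref{s2} treats the region of small curvature, and Section \ref{s3} treats necks. The function $\zeta$ is constructed in Section \ref{s4}. Theorem \ref{rigid} is proved in Section \ref{s5} for $b\ne0$, and in Sections \ref{s6} and \ref{s7} for $b=0$. The other results are deduced in Section \ref{s8}. The appendix contains the explicit inequalities for the Bryant soliton that Section \ref{s7} needs.

\section{Dimension reduction where the curvature is small}\label{s2}

From now on $M$ is admissible and $r=R^{-1/2}$. Constants may depend on $M$, and we pass to subsequences freely. The \emph{limit along $x_i$} is the limit of $(M,r(x_i)^{-2}g(r(x_i)^2t),x_i)$.

\begin{theo}\label{small}
If $R(x_i)\to0$, the limit along $x_i$ exists and is $N\times\R$, where $N$ is a three-dimensional $\kappa$-solution. The rescaled field $\n f$ converges to the unit field of the line.
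\end{theo}

Let $\nu_{x,t}$ be the conjugate heat kernel based at $(x,0)$, and let $\NN_x(\tau)$ be its Nash entropy. We use the following results of Bamler; for complete flows see \cite[Appendix A]{Bam3}.

(i) \cite{Bam1} The function $\NN_x(\tau)$ is nonincreasing in $\tau$ and $C\tau^{-1/2}$-Lipschitz in $x$. The variance of $\nu_{x,t}$ is at most $C|t|$, and $d_{W_1}(\nu_{x,t},\nu_{y,t})\le d(x,y)$. The flow is $\kappa$-noncollapsed. If $\NN_x(\tau)$ is close enough to $0$, the parabolic curvature radius at $x$ is at least $c\sqrt\tau$.

(ii) \cite[Section 2, in particular Theorem 2.46]{Bam2} Call scales $\tau_i\to\infty$ \emph{pinched} at $x_i$ if $\NN_{x_i}(\tau_i/A)-\NN_{x_i}(A\tau_i)\to0$ for each $A>1$. Then the flows rescaled by $\tau_i$ and based at $\nu_{x_i}$ converge, for $t<0$, to a shrinking soliton with isolated orbifold points. The convergence is smooth on the regular part, and $\NN_{x_i}(\tau_i)$ converges to the entropy of the limit.

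In (ii), $\n f$ gives a parallel unit field in the limit. As in \cite[Proposition 3.1]{BCDMZ}, the limit is therefore smooth, and it is $\R^4$ or the product of a line with a quotient of $\Sp^3$ or $\Sp^2\times\R$. Only finitely many entropies occur. Since $R$ is a supersolution of the heat equation, we also have
\begin{equation}\label{mean}
R(x)\ge\int R\,d\nu_{x,t}\qquad(t<0).
\end{equation}

\begin{lem}\label{local}
We have $|\partial_t^j\n^k\Rm|\le C_{jk}r^{-2-k-2j}$. If $R(x_i)\to0$, every local limit along $x_i$ splits in the direction of $\n f$ and has $\Rm\ge0$.
\end{lem}

\begin{proof}
Suppose that the curvature radii $\rho_i\ge c$ at some points $x_i$ satisfy $\rho_i/r(x_i)\to0$. Since $\NN$ is monotone and bounded, there are pinched scales with $\rho_i^2\ll\tau_i\ll r(x_i)^2$. By \eqref{mean} the limit in (ii) is $\R^4$. Hence $\NN_{x_i}(\tau_i)\to0$, which contradicts (i). Shi's estimates now give the first assertion. The splitting follows because $r(x_i)^{-1}f$ has, in the rescaled metric, gradient of length tending to $1$ and Hessian tending to $0$.

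Suppose that $\liminf_{R\to0}\lambda_{\min}(\Rm)/R<0$. A local limit along a sequence realizing this value is a line times a three-dimensional flow on which $\lambda_{\min}/R$ attains a negative space-time minimum. Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the curvature eigenvalues there. The reaction term of $\lambda_3/R$ is a positive multiple of $\lambda_1^2(\lambda_2-\lambda_3)+\lambda_2^2(\lambda_1-\lambda_3)>0$. This contradicts the maximum principle.
\end{proof}

In particular $|\n r|+|\partial_tr^2|\le C$. We note a consequence. Suppose that a complete limit at time $0$ is $\R^2\times\Sigma$. Each ball $B(y,cr(y))\subset\Sigma$ has total curvature at least $c$, and the total curvature of $\Sigma$ is at most $4\pi$. Hence
\begin{equation}\label{surface}
\Sigma\text{ is compact, with diameter at most }Cr.
\end{equation}

\begin{lem}\label{bcbd}
If $R(x_i)\to0$, then $R/R(x_i)$ is bounded on $B(x_i,Ar(x_i))$ for each $A$.
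\end{lem}

\begin{proof}
By (ii), the number $\lim_{\tau\to\infty}\lim_i\NN_{x_i}(\tau r(x_i)^2)$ lies in a finite set. Choose a counterexample for which it is largest, and rescale so that $r(x_i)=1$. Let $l$ be the supremum of the radii on which the curvature stays bounded. Choose $y_i$ with $d(x_i,y_i)\to l$ and $R(y_i)\to\infty$. Minimal geodesics from $x_i$ to $y_i$ converge to a geodesic $\gamma:[0,l)\to N\times\R$ in an incomplete limit, along which $R\to\infty$. Since $|\partial_tr^2|\le C$, this limit contains the full lines in the direction of $\n f$. By the minimality of $l$, the geodesic $\gamma$ lies in $N$.

\emph{Claim: if $\tau_i$ is pinched at $y_i$, $\tau_iR(y_i)\to\infty$ and $d(w_i,y_i)\le C\sqrt{\tau_i}$, then $\tau_iR(w_i)\to\infty$.} Indeed, by (i) the shrinker obtained at $y_i$ is not flat, so it has $R\ge1/|t|$ everywhere. By (i), half of $\nu_{w_i,t}$ remains in a bounded part of it. So \eqref{mean} gives $\liminf\tau_iR(w_i)\ge1/(2|t|)$ for every $t<0$.

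Let $n(\tau)=\lim_i\NN_{y_i}(\tau)$. The claim with $w_i=x_i$ shows that $n(0+)>n(\infty)$. Applied at scales tending to $0$, it shows that $r(\gamma(s))=o(l-s)$. By (i), the number attached to a diagonal sequence approximating $\gamma(s_j)$, $s_j\to l$, is at least $n(0+)$. Such a sequence is therefore not a counterexample. Its limit is complete and contains the line coming from $\gamma$. By \eqref{surface}, near $\gamma(s)$ and at scale $r(\gamma(s))$, the manifold $N$ is close to $\R\times\Sigma$ with $\Sigma$ compact. The function $d(x_\infty,\cdot)$ is close to the linear coordinate.

These regions form a tube on which $d(x_\infty,\cdot)$ is proper onto an interval $(s_0,l)$. Fix a small ball $B$ in the tube. A path from $\gamma(s)$ to $B$ that passes far beyond either of them crosses a cross-section twice and can be shortened. So $\gamma(s)$ is joined to every point of $B$ by a minimal geodesic in the tube. The Bishop--Gromov argument gives $\operatorname{vol}B_N(\gamma(s),Ar)\ge c(Ar)^3$ for $s$ near $l$, with $c$ independent of $A$. On $\R\times\Sigma$ this volume is at most $CAr^3$, a contradiction for large $A$.
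\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
We follow \cite[12.1]{Pe}. The limit at time $0$ is a complete product $N\times\R$ with $\Rm\ge0$. Suppose its curvature is unbounded. Blow-ups of $N$ at points of large curvature split off a line, by Toponogov's theorem. By \eqref{surface}, $N$ then has arbitrarily thin separating necks near infinity. The Sharafutdinov retraction excludes this.

Let $(-T,0]$ be the maximal interval on which the limit exists with curvature bounded on compact subintervals, and suppose $T<\infty$. Hamilton's Harnack inequality gives $R\le C/(t+T)$. By \cite[Lemma 8.3]{Pe}, for every $y$ we have $(\partial_t-\Delta)d_t(y,\cdot)\ge-C(t+T)^{-1/2}$ where $d_t(y,\cdot)\ge\sqrt{t+T}$. Hence $\int d_t(y,\cdot)\,d\nu_{y,t}\le C$. By \eqref{mean}, at time $t$ there is a point of bounded curvature at bounded distance from $y$. Lemma \ref{bcbd} now bounds $R(y,t)$ uniformly in $y$ and $t$. By Lemma \ref{local} the limit extends beyond $-T$, a contradiction.
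\end{proof}

By \cite{Br3,BDS}, the oriented factor $N$ is round, is $\Sp^2\times\R$ or its $\mathbb Z_2$-quotient, is $\Bry$, or is Perelman's oval or its quotient. By Lemma \ref{local} and uniqueness \cite{CZ}, the convergence extends forward to the maximal time interval of $N$.

\section{Necks that start far apart}\label{s3}

Where $R$ is small, identify the level sets $\{f=s\}$ by the flow of $\n f/|\n f|^2$. Mark their intrinsic quantities with a bar, and regard $t=-s$ as time. Their second fundamental form is $O(r^{-2})$. Also $\Rm(\cdot,\n f,\n f,\cdot)=O(r^{-4})$, since the soliton identities express it by $\Delta\Ric$, $\n^2R$ and $\Rm*\Ric$. With $D=\bar\n\overline{\Ric}$ we get
\begin{equation}\label{levelflow}
\partial_t\bar g=-2\overline{\Ric}+O(r^{-4}),\qquad(\partial_t-\bar\Delta)D=\overline{\Rm}*D+O(r^{-7}),
\end{equation}
with the corresponding bounds on derivatives. After rescaling, $\bar g$ converges to the flow $N$ of Theorem \ref{small}. Put $\theta=\min\{1,r^3|D|+r^{-1}\}$ where $R$ is small, and $\theta=1$ elsewhere.

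Let $\lambda$ be the least eigenvalue of $\overline{\Ric}/\bar R$, and let $U_\varepsilon=\{R<\varepsilon,\ \lambda<\varepsilon\}$. Fix $\varepsilon$ so small that $|\partial_sr^2-1|\le1/10$ on $U_\varepsilon$. A \emph{neck ray} is an integral curve $\gamma:[s_0,\infty)\to U_\varepsilon$ of $\n f/|\n f|^2$, with $f(\gamma(s))=s$. Its \emph{scale} is $\rho(s)=r(\gamma(s))$. For $y\in\{f=s\}$, let $\ell(y)$ be the distance from $y$ to $\gamma(s)$ within the level set, divided by $\rho(s)$. Parts (a) and (b) below are a form of neck stability; compare \cite{KL}.

\begin{lem}\label{rays}
(a) There is $\varepsilon'>0$ such that a neck ray starts at each point of $U_{\varepsilon'}$.

(b) If $\rho_i(s_i)/\rho_i(s_{0,i})\to\infty$ for neck rays $\gamma_i$, then the limit $N$ along $\gamma_i(s_i)$ is the cylinder or its quotient.

(c) If neck rays start at $y$ and $y'$, then $d_{g(t)}(y,y')\le d(y,y')+C\sqrt{|t|}$ for $t\le0$.
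\end{lem}

\begin{proof}
On every noncylindrical $N$ we have $\lambda>0$, and $\lambda\to1/3$ along each worldline as $t$ tends to the maximal time. This proves (b). If (a) fails, take the limit along the first exit points from $U_\varepsilon$. It has $\lambda=\varepsilon$ at the base point. Along the forward worldline, either $\lambda\le\varepsilon$ up to the maximal time or $\lambda$ reaches $0$. Both are impossible. Part (c) follows from \cite[Lemma 8.3(b)]{Pe}, since $r\ge c\sqrt{|t|}$ along both worldlines.
\end{proof}

Along such a worldline $f=|t|+O(\log|t|)$. So by (c) there is $C_1\ge10$ such that any two neck rays satisfy $d(\gamma_1(s),\gamma_2(s))\le C_1\max_j\rho_j(s)$ for large $s$. Let $s_*$ be the first level at which this holds, and call $\rho_*=\max_j\rho_j(s_*)$ the \emph{merging scale}. By Lemma \ref{bcbd}, $\rho_1(s_*)$ and $\rho_2(s_*)$ are comparable. If the distance between the initial points tends to infinity, then so does $\rho_*$.

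\begin{theo}\label{tworays}
Let $\gamma_1,\gamma_2$ be neck rays with initial scales in $[\rho_0,2\rho_0]$. Put $w(\rho)=(\rho_0/\rho)^{1/2}$ for $\rho\le\rho_*$, and $w(\rho)=(\rho_0\rho)^{1/2}/\rho_*$ for $\rho\ge\rho_*$. Then
\[
\theta(y)\le C\,w\big(\rho_j(f(y))\big)\,e^{\ell_j(y)},\qquad j=1,2,
\]
where $C$ does not depend on the rays.
\end{theo}

We first identify the linearized solutions.

\begin{lem}\label{liouville}
Suppose that rescaled level set flows converge to $\Sp^2\times\R$ for $t<0$, with axial coordinate $z$ and singular time $0$. Let $\vartheta_i\to0$, and suppose that $\theta/\vartheta_i$ is locally bounded. If the limit $D$ of the rescaled tensors $D/\vartheta_i$ satisfies $|D|\le C|t|^{-5/4}e^{C|z|/\sqrt{|t|}}$ for $t\le-1$, then $|D|=t^{-2}|\alpha_0+\alpha_1z|$ for some constants $\alpha_0,\alpha_1$.
\end{lem}

\begin{proof}
The error in \eqref{levelflow} has relative size $r^{-2}=O(\vartheta_i^2)$, so it disappears in the limit. Use an evolving orthonormal frame with $e_3=\partial_z$, and let $K=1/(2|t|)$. Differentiate the equation $(\partial_t-\Delta)\Ric=2\Rm(\Ric)$ and expand in tensor spherical harmonics. For a component of degree $l$ with $q$ spherical indices this gives
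\[
(\partial_t-\partial_z^2)D_{kij}=\big(q-l(l+1)\big)KD_{kij}+P_{kij}.
\]
Here $P_{ki3}=2KD_{ki3}$ for $i=1,2,3$. For $i,j\le2$, the term $P_{kij}$ is pure trace in $i,j$, and $\sum_{i\le3}P_{kii}=4K(\sum_{i\le3}D_{kii}-D_{k33})$.

If $(\partial_t-\partial_z^2)v=nKv$, then $|t|^{n/2}v$ solves the heat equation. The growth bound then forces $v=0$ when $n\le2$. This removes $D_{k33}$, the part of $D_{kij}$ that is trace free in $i,j\le2$, and all other modes except the following four:
\begin{itemize}
\item the degree $0$ parts of $D_{123}-D_{213}$, of $D_{113}+D_{223}$ and of $\sum_iD_{3ii}$, with $n=4$;
\item the degree $1$ part of $\sum_iD_{kii}$, $k\le2$, with $n=3$.
\end{itemize}

Before the limit, the lowest unit eigenvector $\mathbf e$ of $\overline{\Ric}$ has $\bar\n\mathbf e=O(\vartheta_i)$. As $\Sp^2$ is simply connected, $\mathbf e^\flat=dy+O(\vartheta_i)$ on $\Sp^2\times I$ for a function $y$, where $I$ is any fixed interval. The level spheres of $y$ have second fundamental form $O(\vartheta_i)$ and Gauss curvature $\bar R/2-\overline{\Ric}(\mathbf e,\mathbf e)+O(\vartheta_i^2)$. Stokes' theorem for $d\mathbf e^\flat$ on these spheres removes the mode $D_{123}-D_{213}$. The Kazdan--Warner identity says that the gradient of the Gauss curvature is $L^2$-orthogonal to the conformal vector fields. It removes the mode of degree $1$. The two remaining modes are proportional, by the Bianchi identity. Multiplied by $t^2$, they solve the heat equation with growth $|t|^{3/4}e^{C|z|/\sqrt{|t|}}$. So they are affine in $z$ and constant in $t$.
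\end{proof}

\begin{proof}[Proof of Theorem \ref{tworays}]
For each pair of rays the best constant $S$ is finite, since $\theta\le1$ and $\inf w>0$. Suppose $S_i\to\infty$ for a sequence of pairs. Choose points $y_i$ where the ratio for, say, $\gamma_1$ is at least $S_i/2$. Let $\hat\rho_i=\rho_1(f(y_i))$. Then $w(\hat\rho_i)\to0$, so $\hat\rho_i/\rho_0\to\infty$ and $\rho_*/\rho_0\to\infty$.

On a shortest path in the level set from $\gamma_1$ to $y_i$ we have $\theta\le2e^{\ell-\ell(y_i)}$. Since $|\bar\n r|\le C\theta$, the function $r$ is comparable to $\hat\rho_i$ on this path up to a bounded rescaled distance from $y_i$. By Lemma \ref{bcbd} it is comparable on the whole path. In particular $r(y_i)^{-1}\le Cw(\hat\rho_i)=o(\theta(y_i))$. Rescale by $\hat\rho_i$. Then $D/\theta(y_i)$ has norm bounded below at $y_i$.

Suppose that $\ell(y_i)\to\infty$. By the second variation formula, the integral of the tangential Ricci curvature along the path is bounded above. On the other hand $\rho$ grows at a definite rate backward in time. Hence $\theta/\theta(y_i)\le Ce^{-c\ell(y_i)|t|}$ on a small backward parabolic ball centred at $(y_i,0)$. So $D/\theta(y_i)$ is bounded there and tends to $0$ for $t<0$. By \eqref{levelflow} it is equicontinuous, a contradiction.

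Thus $\ell(y_i)$ is bounded. By Lemma \ref{rays}(b) the limit is a cylinder, after passing to a double cover, and $\theta(y_i)\to0$. Lemma \ref{liouville} applies with $\vartheta_i=\theta(y_i)$. So $\theta/\theta(y_i)$ converges to a nonzero function $|t|^{-1/2}|\alpha_0+\alpha_1z|$. On the limit $z=z_1$ of the first ray this function is $O(|t|^{-1/4})$ as $t\to0$. Hence $\alpha_0+\alpha_1z_1=0$.

If $\hat\rho_i/\rho_*$ tends to $0$ or to $\infty$, the function is bounded for all $t<0$ by $C|t|^{\mp1/4}e^{C|z-z_1|/\sqrt{|t|}}$. Then $\alpha_1=0$. Otherwise the second ray also has a limit $z=z_2$. At the merging level the two rays are at distance $C_1r$, which exceeds the diameter of the sphere. So $z_2\ne z_1$, while $\alpha_0+\alpha_1z_2=0$. In all cases $\alpha_0=\alpha_1=0$, a contradiction.
\end{proof}

Letting $\rho_*/\rho_0\to\infty$ produces worldlines, in $M$ or in a limit, around which
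\begin{equation}\label{decay}
R^{-3/2}|\n R|=O(|t|^{-1/4})\quad\text{within distance }A\sqrt{|t|},\text{ for each }A,\text{ as }t\to-\infty.
\end{equation}
We combine this with the following theorem.

\begin{theo}[Bamler--Lai {\cite[Theorems 1.1 and 1.3]{BL}}]\label{BL}
Let $(M^4,g(t))$ be a complete ancient flow with bounded curvature on compact time intervals. Suppose that $(M,|t|^{-1}g(t),o)\to\Sp^2\times\R^2$ as $t\to-\infty$, and that the flow is not the cylinder. Then one of the following holds.

\textup{(Q)} In cylindrical coordinates around $o$, the rescaled metric differs from the cylinder by $P_tg_{\Sp^2}+h_t+o(1/\log|t|)$ in $C^\infty_{\rm loc}$. Here $P_t$ is a quadratic polynomial on $\R^2$ and $h_t$ is a constant tensor on $\R^2$, both $O(1/\log|t|)$. The leading part of $P_t$ has size comparable to $1/\log|t|$.

\textup{(L)} Let $g'(t)$ be a suitably scaled flow of $\Bry\times\R$, and let $y(\cdot,t)$ be the distance to the line of tips. There are embeddings $\psi_t:\{y(\cdot,t)>Y_0\}\to M$, which agree on their common domains, with $|\n^m(\psi_t^*g(t)-g'(t))|\le C_me^{-c_my}$ for all $m\ge0$.
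\end{theo}

In case (Q), $R^{-3/2}|\n R|\ge c/\log|t|$ somewhere within distance $C\sqrt{|t|}$ of $o$. So \eqref{decay} excludes (Q).

\begin{cor}\label{round}
The factor $N$ in Theorem \ref{small} is never an oval or its quotient. If it is $\Sp^3/\Gamma$ for one sequence, then $R\to0$ at infinity and $M$ strongly dimension reduces to $\Sp^3/\Gamma$.
\end{cor}

\begin{proof}
Suppose that $N$ is an oval or its quotient. Start neck rays at points converging to a fixed, sufficiently good neck point of $N$. Their initial scales $\rho_{0,i}$ tend to infinity. Pair each with one fixed neck ray, restarted at scale $\rho_{0,i}$. If $\rho_*/\rho_{0,i}$ is bounded, then $N$ is cylindrical by Lemma \ref{rays}(b). Otherwise the universal cover of $N\times\R$ satisfies \eqref{decay}, and hence (L). This is impossible, since it has linear volume growth.

If $N$ is round, then $M$ has compact, almost round level set components of arbitrarily small curvature. Follow them as $f$ increases. While they are almost round, $r^2$ increases at a definite rate. A first loss of a fixed small pinching would produce an oval in the limit. So one of them sweeps out an end on which $R\to0$ and all limits are $(\Sp^3/\Gamma)\times\R$. By \cite{MW}, a steady soliton that is not Ricci flat has only one end.
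\end{proof}

\section{Solitons with dominant linear mode}\label{s4}

In Sections \ref{s4}--\ref{s7} we assume (L) and use $\psi=\psi_0$ as a chart. Let $z$ be the coordinate of the line. Let $f'$ be the potential of the Bryant factor, with $\min f'=0$ and $R_{g'}+|\n f'|^2=c^2$.

\begin{prop}\label{zeta}
After adding a constant to $f$ and possibly reversing $z$, there are $b\in[0,1)$ with $b^2+c^2=1$ and a function $\zeta$ with $L\zeta=b$ that have the following properties. Put
\[
x=f-b\zeta,\qquad\xi=\n\zeta,\qquad H=\n^2\zeta,\qquad\delta=1-|\xi|^2,\qquad\beta=\xi\cdot\n f.
\]

(a) In the chart, $\zeta-z$, $x-f'$ and their derivatives decay exponentially in $y$. The complement of the chart lies within bounded distance of $\psi(\{y=Y_0+1\})$. In particular $x$ is bounded below, $(x,\zeta)$ is proper, and $\operatorname{vol}\{x\le s,\ |\zeta-s'|\le1\}\le C(1+s^2)$ for all $s,s'$.

(b) We have $\delta\ge0$, $|H|^2+|\n H|^2\le C\delta$, and $\delta+|H|\le C_ke^{-kx}$ for each $0<k<1$. If $b=0$, then $\beta^2\le R\delta$.

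(c) If $x(p_i)$ is bounded and $\delta(p_i)\to0$, then $(M,x,\zeta-\zeta(p_i),p_i)$ subconverges to $(\Bry\times\R,f',z)$.
\end{prop}

\begin{proof}
(a) We first show that all points of sufficiently small curvature lie in the chart. Let $p\in U_{\varepsilon'}$ have small curvature. By Lemma \ref{rays}(c), for $t\ll0$ its worldline is within $C\sqrt{|t|}$ of a worldline of the chart, on which $y$ is comparable to $|t|$. So it lies in the chart at such times. It can leave only through a region where $R$ is bounded below, and $R\le R(p)$ along it. Hence $p$ lies in the chart, with $y(p)$ comparable to $r(p)^2$. By Theorem \ref{small} and Corollary \ref{round}, every point of small curvature is within distance $Cr$ of such a point $p$. So it lies in the chart too.

Every pointed limit of $(M,g)$ is flat or admissible, and therefore has $\inf R=0$ by (ii). So every point of $M$ is within bounded distance of a point of small curvature. This proves the second sentence of (a). Lemma \ref{rays}(c), used at a fixed large $|t|$, also shows that points of the chart at bounded distance in $M$ have bounded difference in $z$. Hence $z$ extends from the far part of the chart to a function $\zeta_1$ on $M$ with bounded derivatives of all positive orders.

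The function $f-f'$ has bounded gradient and exponentially small Hessian. The sectional curvatures of $\Bry$ are at least $C^{-1}y^{-2}$ for large $y$. So the Ricci identity shows that the $\Bry$-component of $\n(f-f')$ is exponentially small. Integrating along radial lines gives $f=f'+bz+\text{const}$, up to an exponentially small error. Since $|\n f|\to1$, we have $b^2+c^2=1$.

Thus $L\zeta_1-b$ decays exponentially. For $0<\alpha\le1$ we have $LR^\alpha\le-\frac\alpha2R^{1+\alpha}$. Solving Dirichlet problems on an exhaustion therefore gives $\zeta$ with $L\zeta=b$ and $|\zeta-\zeta_1|\le CR^{1/2}$. For $0<k<1$ and large $y$ we have $Le^{-kf'}\le-c_ke^{-kf'}$. Comparison with $Ce^{-kf'}+\varepsilon R^{1/4}$, by the Omori--Yau principle, gives the exponential decay.

(b) Bochner's formula gives $L\delta=-2|H|^2$. Comparison with $-\varepsilon R^{1/4}$ gives $\delta\ge0$. The weak Harnack inequality gives $\int_{B(p,2)}\delta\le C\delta(p)$, hence $\int_{B(p,1)}|H|^2\le C\delta(p)$. Since
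\begin{equation}\label{lich}
LH=-2\Rm(H),
\end{equation}
elliptic estimates give $|H|^2+|\n H|^2\le C\delta$. As $\Rm\to0$ for $x\to\infty$, the functions $e^{-kx}$ are barriers for $|H|$. Integrating $\n\delta=-2H\xi$ from infinity gives the same bound for $\delta$. If $b=0$, the argument for $\delta\ge0$ applies to every function $f\cos\alpha+\zeta\sin\alpha$. This gives $\beta^2\le R\delta$.

(c) By the strong maximum principle the limit has $\delta=0$, so $H=0$. It is a line times a nonflat noncollapsed steady $3$-soliton with potential $x$. This is $\Bry$ by \cite{Br2}. Part (a) fixes its scale and the additive constant in $x$.
\end{proof}

To prove Theorem \ref{rigid} it suffices to show that $\delta\equiv0$. We will use the weights $\chi=\chi_T(\zeta)=1/\cosh(\zeta/T)$, $T\ge1$. They satisfy $|\chi'|,|\chi''|\le\chi/T$ and $\int_\R|\chi'|=2$. Note that if $\int_{\{x\le s\}}\delta<\infty$ for one large $s$, then by (c) the soliton converges to the same model at both ends $\zeta\to\pm\infty$.

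\section{Rigidity when the potential is tilted}\label{s5}

\begin{theo}\label{tilted}
If $b>0$, then $\delta\equiv0$.
\end{theo}

Let $dm=e^xdV$, $\bar x=x-\inf x+1$, $F=\delta+|H|$ and $k=\xi\cdot\n x=b\delta-\tr H$. Then $Lx=c^2$ and $|k|\le CF$. The adjoint of $L$ with respect to $dm$ is
\[
L^*v=Lv-2b\,\xi\cdot\n v-b^2\delta v.
\]

\begin{lem}\label{flux}
There are $s_1$ and $C$ with the following property. Let $I_T=\int_{\{\bar x\le s_1\}}\chi\delta\,dm$. For all large $\varrho$ and all $T\ge T(\varrho)$,
\[
\int_{\{\bar x\le4\varrho\}}\chi\bar x^{-5/2}F\,dm\le CI_T,\qquad\int_{\{\bar x\le2\varrho\}}\chi\delta\,dm\ge C^{-1}\varrho^{9/10}I_T.
\]
\end{lem}

\begin{proof}
Let $\Lambda$ be the largest eigenvalue of $\Rm$ on symmetric $2$-tensors, and put $P=2\Lambda_++2|H|$. By \eqref{lich}, $LF\ge-PF$. On the model, $\Lambda$ is at most the largest Ricci eigenvalue, which is less than $R/2$. There also $Le^{-x}=-Re^{-x}$, so $(L+P)e^{-x}<0$. On both the model and $M$, we have $P\le(1+o(1))c^2/\bar x$ as $x\to\infty$.

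Put $v=e^{-x}+\varepsilon_0\bar x^{-3/2}e^{-\bar x/\varrho}$. For small $\varepsilon_0$, these facts give
\[
(L^*+P)v\le-c_0(\bar x^{-1}+\varrho^{-1})v
\]
on the whole model, with $c_0>0$ independent of large $\varrho$. After decreasing $c_0$, the same inequality holds on $M$ where $\bar x\ge s_1$, for a large $s_1$. By Proposition \ref{zeta}(c) it also holds where $\bar x\le s_1$ and $\delta$ is below a fixed threshold. Test $LF\ge-PF$ against $\chi v$; the integrals converge by Proposition \ref{zeta}(b). The derivatives of $\chi$ contribute at most $CT^{-1}\int\chi vF\,dm$, which is absorbed. The set where $\delta$ is above the threshold contributes at most $CI_T$. This proves the first estimate.

For a large fixed $s_2$, let $v_0=(\bar x^{1/10}-s_2^{1/10})_+$. Then $L^*v_0\ge C^{-1}\bar x^{-9/10}\mathbf 1_{\{\bar x>s_2\}}$ weakly. Cut $v_0$ off on $\varrho\le\bar x\le2\varrho$, multiply by $\chi$, and test $L\delta\le0$. This gives
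\[
\int_{\{s_2\le\bar x\le s_2+1\}}\chi\delta\,dm\le C\varrho^{-9/10}\int_{\{\varrho\le\bar x\le2\varrho\}}\chi\delta\,dm.
\]
By the weak Harnack inequality the left side is at least $C^{-1}I_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tilted}]
Let $\eta$ be a standard cutoff function of $\bar x/\varrho$, equal to $1$ for $\bar x\le2\varrho$ and to $0$ for $\bar x\ge4\varrho$. An \emph{end term} is an integral $\int\chi'\Phi\,dm$ or $\int\chi''\Phi\,dm$, where $\Phi$ is a continuous function of $x,\delta,k,|\n x|^2$ that is independent of $T$ and vanishes for $\bar x\ge4\varrho$. Write $\simeq$ for equality up to end terms and errors bounded by
\[
C\int_{\{\bar x\le4\varrho\}}\chi\bar x^{-19/10}F\,dm\le C\varrho^{3/5}I_T.
\]
Terms quadratic in $F$ are errors of this kind. All integrals below are taken with respect to $dm$.

For every $\Phi$ supported in $\{\bar x\le4\varrho\}$,
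\begin{equation}\label{parts}
\int\chi(\xi\cdot\n\Phi+b\delta\Phi)=-\int\chi'|\xi|^2\Phi.
\end{equation}
Thus $\int\chi\eta'k\simeq-b\int\chi\eta\delta$. Bochner's formula gives $Lk=2\langle\n^2x,H\rangle$. Testing it against $\chi\eta$, we get
\begin{equation}\label{momentum}
-bc^2\int\chi\eta\delta\simeq c^2\int\chi\eta'k\simeq2\int\chi\eta\langle\n^2x,H\rangle.
\end{equation}
By the asymptotics of the Bryant soliton, $|\n x|^2=c^2+O(\bar x^{-1})$ and
\[
2\n^2x=\bar x^{-1}(c^2g-dx^2-c^2d\zeta^2)+O(\bar x^{-19/10}).
\]
Moreover $H(\xi,\xi)=-\frac12\xi\cdot\n\delta$ and $H(\n x,\n x)=\n x\cdot\n k-\frac12\xi\cdot\n|\n x|^2$. So the right side of \eqref{momentum} is
\[
\simeq\int\frac{\chi\eta}{\bar x}\Big(c^2b\delta-c^2k-\n x\cdot\n k+\tfrac12\xi\cdot\n\big(|\n x|^2-c^2+c^2\delta\big)\Big).
\]
The last term is $\simeq0$ by \eqref{parts}. The second and third cancel after an integration by parts, because $\Delta x+|\n x|^2=c^2-bk$. Hence $bc^2\int\chi\eta(1+1/\bar x)\delta\simeq0$.

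By Lemma \ref{flux}, this integral is at least $C^{-1}\varrho^{9/10}I_T$. Fix $\varrho$ large. Then $I_T$ is bounded by a sum of end terms. End terms are bounded uniformly in $T$, so $\int_{\{\bar x\le s_1\}}\delta<\infty$. Therefore $M$ converges to the same model as $\zeta\to\pm\infty$. The integral of $\Phi$ per unit length in $\zeta$ then has equal limits at the two ends, so each end term tends to $0$ as $T\to\infty$. Thus $\delta=0$ on $\{\bar x\le s_1\}$, and hence everywhere.
\end{proof}

\section{A lower bound for the area of the fibres}\label{s6}

Now let $b=0$, so that $x=f$. Write the Bryant metric as
\[
g_B=\frac{ds^2}{p_0(s)}+\varphi(s)^2g_{\Sp^2}.
\]
Here $s\ge0$ is the potential, $R_0(s)$ is the scalar curvature, and $p_0=1-R_0$. The function $\varphi$ is increasing. As $s\to\infty$, we have $R_0\sim1/s$ and $(\varphi^2)'=2+O(1/s)$, and these asymptotics may be differentiated \cite{Bry}.

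\begin{theo}\label{area}
For almost every $(s,s')$ with $s>0$, the surface $\{f=s,\ \zeta=s'\}$ has area at least $4\pi\varphi(s)^2$.
\end{theo}

\begin{proof}
Fix $\varepsilon>0$ and let $\Lambda=1+\alpha$, with $\alpha>0$ small. Give $\Bry$ the metric $\hat g=\Lambda g_B$, and put $\hat f=\Lambda s$. Then $\hat\Delta\hat f+\hat\n s\cdot\hat\n\hat f=1$ and $\hat\n^2\hat f\ge0$.

We first construct a $1$-Lipschitz map $\Psi_0:M\to(\Bry,\hat g)$. Let $F_1$ be the increasing solution of $F_1'=\Lambda^{1/3}p_0(F_1/\Lambda)^{1/2}$ with $F_1(\alpha^{-2})=0$. Let $F_2(s)=s-\varepsilon-C_0\alpha\log s$. Put $F=\min\{F_1,F_2\}$ for $s\ge\alpha^{-2}$. Then $F=F_2$ for $s\ge C\alpha^{-3}$. Since $\varphi^2-s(\varphi^2)'=O(\log s)$, a fixed large $C_0$ gives
\[
\Lambda\varphi(F/\Lambda)^2\le\varphi(s)^2-\varepsilon,\qquad F'^2\le(1-\alpha/4)\Lambda p_0(F/\Lambda).
\]
In the chart, send the point with $f'=s\ge\alpha^{-2}$ to the point with $\hat f=F(s)$ and the same angular coordinate. Send the rest of $M$ to the tip. The room in the two inequalities exceeds the exponentially small difference between $g$ and $g'$. So this map $\Psi_0$ is $1$-Lipschitz.

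Evolve it by
\[
\partial_t\Psi=\Delta_{g,\hat g}\Psi+d\Psi(\n f)-(\hat\n s)\circ\Psi.
\]
Up to diffeomorphisms, this is the harmonic map heat flow between the two Ricci flows. Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the singular values of $d\Psi$. Since $\Ric=\n^2f$, Bochner's formula gives, in the barrier sense,
\[
(\partial_t-L)\lambda_1^2\le2\lambda_1^2\sum_{j=2,3}\hat K_{1j}(\lambda_j^2-1)\le C\lambda_1^2(\lambda_1^2-1)_+,
\]
where $\hat K_{1j}\ge0$ are sectional curvatures of the target. Both manifolds have bounded geometry. Approximate $\Psi_0$ by smooth maps with Lipschitz constants tending to $1$. We obtain a solution for all $t\ge0$. Each $\Psi_t$ is $1$-Lipschitz and is joined to $\Psi_0$ by a homotopy of bounded length.

Since $\Psi_t$ is $1$-Lipschitz and $\hat\n^2\hat f\ge0$, we have $(\partial_t-L)(\hat f\circ\Psi)\ge-1=(\partial_t-L)f$. The functions $\log(f+t+C)$ and $e^{-f/2-t/4}$ are supersolutions of $\partial_t-L$. Hence
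\[
f-\hat f\circ\Psi_t\le2\varepsilon+C_0\alpha\log(f+t+C)+\exp\big(C\alpha^{-3}-f/2-t/4\big).
\]
Fix $s>3\varepsilon$ and take $t=\alpha^{-4}$. For small $\alpha$, the map $\Psi_t$ sends $\{f\ge s\}$ into $\{\hat f\ge s-3\varepsilon\}$. Compose it with the radial projection to the sphere $\{\hat f=s-3\varepsilon\}$, which is $1$-Lipschitz. On the fibres of $(f,\zeta)$ with $f$ very large, the composite has degree $\pm1$. A generic fibre over $(s,s')$ is homologous to these within $\{f\ge s,\ \zeta=s'\}$. So its area is at least $4\pi\Lambda\varphi((s-3\varepsilon)/\Lambda)^2$. Let $\alpha\to0$ and then $\varepsilon\to0$.
\end{proof}

\section{A divergence inequality}\label{s7}

\begin{theo}\label{untilted}
If $b=0$, then $\delta\equiv0$.
\end{theo}

On $\Bry$, regard the radial Ricci eigenvalue as a function $u(R)$ of $R\in(0,1]$. Put
\[
p=1-R,\qquad a=\frac{R-u}2,\qquad\sigma=\frac{a-u}p,\qquad\tau=u'(R).
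\]
Thus $a$ is the spherical Ricci eigenvalue. The identity $\dv_f\Ric=0$ becomes
\begin{equation}\label{ode}
(1-2\tau)u=2a\sigma.
\end{equation}
As $R\to0$ we have $u\sim R^2/2$, $\tau\sim R$ and $\sigma\sim R/2$. Define a concave $C^1$ function
\[
\kappa(R)=\begin{cases}\frac{30}7R,&R\le0.09,\\[2pt] \frac35-\frac{150}7(0.19-R)^2,&0.09\le R\le0.19,\\[2pt] \frac35,&R\ge0.19,\end{cases}
\]
and put
\[
m=\frac{\kappa-2\tau+2\sigma}{2u},\qquad n=2am,\qquad\lambda=n-1+\tau,\qquad w=\exp\int_R^1m,\qquad\gamma=\frac3{4w}.
\]
We show in the appendix that $m\ge0$.

All these functions are now evaluated at the scalar curvature of $M$, so that $p=|\n f|^2$. Put $R_0(s)=1$ for $s\le0$, and let
\[
\kappa_f=\kappa(R_0(f)),\qquad v=\exp\Big(-\int_0^f\kappa(R_0(s))\,ds\Big),\qquad W=wv,
\]
\[
B=\frac v2\int_{R_0(f)}^Rw(R')\big(\kappa(R')-\kappa_f\big)\,dR'\ge0.
\]
Write $S=\Ric$, $X=S\n f-u\n f$ and $Z=2\beta\xi+\delta\n f$. The vector field we use is
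\begin{equation}\label{V}
V=W(X+aZ)+B\n f+\tfrac34v\Big(\beta(\n\beta-2S\xi)+\big(\tfrac45-\tfrac12\kappa_f\big)\beta^2\n f\Big).
\end{equation}
It vanishes on $\Bry\times\R$. The term $WX$ is of the type used in \cite{Br1}.

\begin{prop}\label{div}
There is $c_0>0$ such that $\dv_fV\ge c_0aW\delta$ on $M$. For large $f$ we have $\dv_fV\ge(1-C/f)aW\delta$.
\end{prop}

\begin{proof}
From $\n R=-2S\n f$ and $\n\beta=S\xi+H\n f$ we obtain
\begin{gather*}
\dv_fX=|S|^2-u+2\tau S(\n f,\n f),\qquad\dv_fZ=2S(\xi,\xi)+\delta,\\
\n a=-(1-\tau)(X+u\n f),\qquad\n\log W=2mX+(\kappa-\kappa_f-2\tau+2\sigma)\n f.
\end{gather*}
Let $S_0=a(g-\xi\otimes\xi)-\sigma\n f\otimes\n f$. Then $\tr(S-S_0)=-a\delta$ and $|S_0|^2=2a^2+u^2+a^2\delta^2+2a\sigma\beta^2$. Complete the square in $S$. The constant terms cancel by \eqref{ode}, and we find
\begin{align*}
W^{-1}\dv_f\big(W(X+aZ)\big)={}&|S-S_0|^2-a^2\delta^2+2m|X|^2+\lambda X\cdot Z+(\kappa-\kappa_f)X\cdot\n f\\
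&+a\delta-(a\kappa_f-\lambda u)(\delta p+2\beta^2)-2a\sigma\beta^2.
\end{align*}

Next, regarding $B$ as a function of $(R,f)$,
\[
\dv_f(B\n f)=-W(\kappa-\kappa_f)X\cdot\n f+B+p(\partial_f-2u\partial_R)B.
\]
The last two terms have nonnegative sum, by Lemma \ref{Blemma}.

Finally, $\dv_f(\n\beta-2S\xi)=0$. Let $k_1=\frac45-\frac12\kappa_f$, which is nondecreasing in $f$. Completing the square in $\n\beta$, we see that the weighted divergence of the last term of \eqref{V} is at least
\[
\gamma W\Big(-|S\xi|^2+\tfrac85\beta S(\xi,\n f)+\big(k_1-(k_1^2+\tfrac14\kappa_f^2)p\big)\beta^2\Big).
\]
The coefficient of $\beta^2$ is concave in $\kappa_f\in[0,\frac35]$. It is at least $0.16+0.34R$ at both endpoints. Also $S(\xi,\n f)=X\cdot\xi+u\beta$. Altogether $\dv_fV\ge W\mathcal D$, where
\begin{equation}\label{calD}
\begin{split}
\mathcal D={}&|S-S_0|^2-a^2\delta^2-\gamma|S\xi|^2+2m|X|^2+X\cdot(\lambda Z+1.6\gamma\beta\xi)\\
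&+a\delta-(a\kappa_f-\lambda u)(\delta p+2\beta^2)-2a\sigma\beta^2+\gamma(0.16+0.34R+1.6u)\beta^2.
\end{split}
\end{equation}
The required bounds for $\mathcal D$ are algebraic. They are proved in Lemma \ref{Dlemma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{untilted}]
Let $\mathcal E_T$ denote any quantity bounded in absolute value by
\[
C\int|\chi'|(2+|f|)^C(|X|+|\beta|)\,dV.
\]
Since $X$ and $\beta$ decay exponentially in $f$, these quantities are bounded uniformly in $T$.

\textbf{Step 1: the area bound.} Put $\mu_0=4\pi\varphi^2\sqrt{p_0}$ and $h=R_0/p_0$, so that $\mu_0'=h\mu_0$. For $s>0$ let
\[
Y(s)=\frac1{\mu_0(s)}\int_{\{f=s\}}\chi|\n f|\,dA-\int_\R\chi.
\]
This function decays exponentially as $s\to\infty$. Since $f$ is real analytic, its critical set has measure zero. So the divergence theorem shows that $Y$ is locally absolutely continuous, with
\[
\mu_0Y'=\int_{\{f=s\}}\frac{\chi(R-ph)+\chi'\beta}{|\n f|}\,dA.
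\]
Theorem \ref{area}, the coarea formula and $|\xi|\le1$ give $\sqrt{p_0}\int_{\{f=s\}}\chi\,dA\ge\mu_0\int_\R\chi$. Also $2\sqrt{pp_0}\le p+p_0=2p+p_0(R-ph)$. Hence
\[
2Y+p_0Y'\ge\frac{p_0}{\mu_0}\int_{\{f=s\}}\frac{\chi'\beta}{|\n f|}\,dA.
\]
At $s=0$ the integrating factor $\exp\int2/p_0$ vanishes like $s^3$, the function $\mu_0$ vanishes like $s^{3/2}$, and $Y$ is bounded below. Therefore
\begin{equation}\label{Y}
Y(s)\ge-C\int_{\{f<s\}}e^{f-s}|\chi'\beta|\,dV\qquad(s\ge1).
\end{equation}

\textbf{Step 2: the test function.} Let $j(s)$ be the value of $uW$ at $R=R_0(s)$, $f=s$. For large $s_1$ and $N$ put
\[
K(s)=(s-s_1)_+^N,\qquad k(s)=\int_{-\infty}^s|h'|K,\qquad\eta(s)=\int_s^\infty\frac{ke^{-s'}}{j\mu_0}\,ds'.
\]
The logarithmic derivatives of $|h'|$, $j$ and $\mu_0$ are $O(1/s)$. So for $s>s_1$,
\begin{equation}\label{growth}
sk'\ge(N-C)k,\qquad\eta\ge\Big(1+\frac{N-C}s\Big)|\eta'|,
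\end{equation}
with $C$ independent of $N$. Since $m\sim23/(7R)$, we have $\gamma=O(R^2)$. By Proposition \ref{zeta}(b), for $f\ge s_1$,
\[
|V\cdot\n f-WX\cdot\n f-Bp|\le(1+C/f)aW\delta.
\]
Integrate $\dv_f(\chi\eta V)$ against $e^fdV$. For large $N$, Proposition \ref{div} and \eqref{growth} give
\begin{equation}\label{total}
C^{-1}\int\frac{\chi\eta aW\delta}{2+|f|}\,e^fdV+I\le\mathcal E_T,\qquad I=-\int\frac{\chi k}{j\mu_0}\big(WX\cdot\n f+Bp\big)\,dV.
\end{equation}

\textbf{Step 3: the sign of $I$.} On $\{f\ge s_1\}$ define $E$ by $R=R_0(f+E)$. Then $E$ decays exponentially and $X=u\n E$. Let
\[
J=\frac1{j(f)}\int_0^E(uW)\big(R_0(f+E'),f\big)\,dE'.
\]
The logarithmic derivative of the integrand in $E'$ is $\kappa-4\tau+2\sigma\sim\frac97R$. Hence $E\le J\le E+CE^2/f$. The same asymptotics give
\[
j^{-1}(WX\cdot\n f+Bp)=\n J\cdot\n f+O(E^2/f^2).
\]
Moreover
\[
R-ph(f)=p\big(h(f+E)-h(f)\big)=O(|E|/f^2),\qquad E\ge\frac{h(f+E)-h(f)}{h'(f)}+\frac{E^2}{2f}.
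\]
Integrating by parts, we get
\begin{align*}
I&=\int\frac\chi{\mu_0}\Big(k'pJ+O(kE^2/f^2)\Big)dV+\mathcal E_T\\
&\ge-\int\frac{\chi K}{\mu_0}(R-ph)\,dV+\int\frac{\chi E^2}{\mu_0f^2}\Big(\frac{pfk'}2-Ck\Big)dV+\mathcal E_T.
\end{align*}
The second integral is nonnegative by \eqref{growth}. The first equals $-\int KY'\,ds+\mathcal E_T=\int K'Y\,ds+\mathcal E_T$. By \eqref{Y} we conclude that $I\ge\mathcal E_T$.

So the first integral in \eqref{total} is at most $\mathcal E_T$. Letting $T\to\infty$ shows that $\delta$ is integrable on each set $\{f\le s\}$. By Proposition \ref{zeta}(c), $X$ and $\beta$ then tend to $0$ as $|\zeta|\to\infty$ with $f$ bounded. Hence $\mathcal E_T\to0$, and so $\delta\equiv0$.
\end{proof}

Theorem \ref{rigid} follows from Theorems \ref{tilted} and \ref{untilted} and Proposition \ref{zeta}(c).

\section{Proofs of Theorem \ref{nodecay}, Theorem \ref{main} and Corollary \ref{models}}\label{s8}

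\begin{proof}[Proof of Theorem \ref{nodecay}]
Let $M'$ be a limit of $(M,g,f-f(p_i),p_i)$. The conjugate heat kernels converge with uniform Gaussian bounds, so $M'$ is admissible. By (ii), $\inf_{M'}R=0$. No factor $N$ arising from $M'$ is round. Otherwise a diagonal sequence would give a round factor for $M$, and $R$ would decay by Corollary \ref{round}. So $M'$ contains points where $R$ and the least eigenvalue of $\overline{\Ric}/\bar R$ are as small as we wish. Fix such a point $o$, and let $o_i\in M$ converge to it. Neck rays $\gamma$ and $\gamma_i$ start at $o$ and $o_i$.

For fixed $i$, the merging scale of $\gamma_i$ and $\gamma_j$ tends to infinity with $j$. Theorem \ref{tworays} gives $\theta\le C\rho^{-1/2}e^\ell$ around each $\gamma_i$, uniformly in $i$. The same bound follows around $\gamma$. So \eqref{decay} holds for all these rays.

We claim that no limit along $\gamma$ is the quotient $(\Sp^2\times\R)/\mathbb Z_2$. In the quotient flow, the distance from a worldline to the central $\mathbb{RP}^2$ is constant, while $r$ grows backward in time. If the quotient occurred, then at some fixed large scale each $\gamma_i$ with $i$ large would be within distance $r$ of the centre of an approximate quotient. By Lemma \ref{rays}(b), applied each time the scale doubles, this would persist at all larger scales. Two such rays with large merging scale would be at distance less than $10r$ at their merging level. This contradicts the choice of $C_1$.

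Thus Theorem \ref{BL} applies to $(M',o)$, and (L) holds. By Theorem \ref{rigid}, $M'$ is $\Bry\times\R$. If $M$ does not weakly dimension reduce to the quotient, the same reasoning applies to $(M,o_i)$ for a fixed large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{local}, $|\Rm|$ and $R$ are comparable. Let $p_i\to\infty$. After passing to a subsequence, either $R(p_i)\to0$ or $\inf R(p_i)>0$. Theorem \ref{small} applies in the first case and Theorem \ref{nodecay} in the second. So $M$ dimension reduces to $3$-manifolds. If (1) fails, Corollary \ref{round} gives the list in (2), and $\Bry$ occurs by \cite[Theorem 1.3]{CDM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{models}]
The soliton has bounded curvature by \cite[Theorem 1]{CFSZ}. Its Nash entropy is bounded below by Perelman's monotonicity; see \cite{BCMZ}. So it is admissible unless it is Ricci flat. In that case it has Euclidean volume growth, and it is ALE by \cite{CN}.
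\end{proof}

\appendix
\section{Inequalities for the Bryant soliton}

We use the notation of Section \ref{s7}. All decimals are exact rational numbers, and bounds are rounded in the safe direction. Equation \eqref{ode} reads
\[
\tau=\mathcal T(R,u):=\frac12-\frac{(R-u)(R-3u)}{4up},\qquad\partial_u\mathcal T=\frac{R^2/u^2-3}{4p}.
\]
Smoothness at the tip gives $u=\frac13-\frac25p+\frac3{350}p^2+O(p^3)$. We write $y=u/a$. By \eqref{ode},
\begin{equation}\label{lam}
\lambda=\frac{\kappa-2\tau+\sigma}y-\frac12.
\end{equation}

\subsection{Bounds for $u$}

\begin{lem}\label{convex}
The function $u$ is convex, with $0<\tau\le\frac25$, $\sigma\le\frac1{10}$ and $\tau-\sigma\le\frac3{10}$. The functions $u,a,\tau,\sigma,y$ increase with $R$.
\end{lem}

\begin{proof}
Near $R=1$ we have $\tau'>0$. At a largest zero of $\tau'$ we would have $\tau<\frac25$ and $u<R/3$. Differentiating $(2-4\tau)up=(R-u)(R-3u)$ once shows that $\tau>0$ there. Differentiating twice gives $2up\,\tau''=-(1-2\tau-\tau^2)<0$, which is impossible. So $u$ is convex. Since $u(0+)=0$, the quotient $u/R$ increases. Also $(2\sigma+1)/3$ is the mean of $\tau$ over $[R,1]$. This gives the monotonicity statements and $\sigma\le\frac1{10}$.

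Near $R=1$ we have $\tau-\sigma=\frac3{10}-\frac3{700}p+O(p^2)$. At any $R<1$ where $\tau-\sigma=\frac3{10}$, equation \eqref{ode} gives $\sigma=0.4u/(R+u)$ and
\[
(\tau-\sigma)'=\frac{\sigma R}{2u^2}\Big(\tau-\frac{1.1u}R\Big)>0.
\]
So there is no such $R$.
\end{proof}

Convexity gives $u\ge\frac13-\frac25p$ and the following bounds $u^-\le u\le u^+$.
{\small
\[
\begin{array}{c|cccccccccccc}
R&.7&.5&.4&.35&.3&.275&.25&.225&.2&.18&.165&.15\\\hline
10^4u^+&2148&1377&1002&818&640&553&468&386&308&248.3&206&166.5\\
10^4u^-&&1333&970&790&614&529&446&365&288&230&189&151
\end{array}
\]}
To check them, let $R'<R$ be consecutive nodes and $d=R-R'$. Convexity gives $u(R')+d\,\tau(R')\le u(R)\le u(R')+d\,\tau(R)$. The entries satisfy
\[
u^+(R')+d\,\mathcal T(R',u^+(R'))\ge u^+(R),\qquad u^-(R')\le u^-(R)-d\,\mathcal T(R,u^-(R)),
\]
and $d\,\partial_u\mathcal T(R,u^-(R))\le1$. The induction starts from $u(1)=\frac13$ and $u(0.5)\ge\frac2{15}$. The table bounds $a,\tau,\sigma,y$ at the nodes, and Lemma \ref{convex} bounds them between the nodes. In particular $\sigma\ge0.0588$ for $R\ge0.15$.

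\begin{lem}\label{smallR}
(a) For $R\le0.2$ we have $y\ge R(1+R)$, $\tau\ge R$ and $\sigma\le R/2$.

(b) For $R\le0.15$ we have $u\le\bar u:=R^2/2+1.6R^3$ and
\[
\tau\le\mathcal T(R,\bar u)\le\min\{2.1R,\ 0.022+1.64R\},\qquad\sigma\ge0.39R,\qquad y\le\tfrac53R.
\]

(c) We have $m\ge0$ everywhere, $\lambda\ge-0.3$ for $R\le0.15$, and $\lambda<0$ for $R\ge0.2$.
\end{lem}

\begin{proof}
For $u_c=R^2/2+cR^3$ one has
\[
\mathcal T(R,u_c)=\frac{(2c+1)R+2cR^2-3(R/2+cR^2)^2}{2(1+2cR)(1-R)}.
\]
For $c=\frac12$ and $R\le0.2$ this lies in $[R,u_c')$, and $u_c(0.2)<u^-(0.2)$. Hence $u\ge u_c$ on $(0,0.2]$, which gives (a).

For $c=1.6$, the inequality $\mathcal T>u_c'$ is equivalent to $2.2-11.55R-19.52R^2+23.04R^3>0$. This holds for $R\le0.15$. Since $\bar u(0.15)=u^+(0.15)$, we get $u\le\bar u$. The bound $0.022+1.64R$ is equivalent to
\[
0.044-0.8232R+(4.6252-5.696R+7.68R^2)R^2\ge0.
\]
The bracket is at least $3.94$, and the resulting quadratic has no real root. The other bounds in (b) follow by substitution.

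By (b), for $R\le0.15$,
\begin{equation}\label{varpi}
4\tau-2\sigma-2\kappa\le0.088+5.78R-2\kappa.
\end{equation}
The right side is convex and is at most $-0.16$ at $R=0.09$ and $R=0.15$. For $R\le0.09$ we have $2\tau-\sigma-\kappa\le-0.47R$. In both ranges \eqref{lam} gives $\lambda\ge-0.3$, and so $m>0$. On $[0.15,0.19]$ the table gives $\tau-\sigma\le0.26<\kappa/2$. For $R\ge0.19$, Lemma \ref{convex} gives $m\ge0$. Finally, for $R\ge0.2$ we have $\tau\ge0.288$ and $y\ge0.33$, so $\lambda<0$.
\end{proof}

\subsection{The function $B$}

\begin{lem}\label{Blemma}
$B+p(\partial_f-2u\partial_R)B\ge0$.
\end{lem}

\begin{proof}
Write $R=R_0(s)$ with $s\ge0$. Then $\partial_f-2u\partial_R=\partial_f+\partial_s$, and $B$ is the integral of $uW|\kappa-\kappa_f|$ with respect to $s'$ between $\max\{f,0\}$ and $s$. For $R<0.19$ put
\[
\Phi=\frac{d(2u\kappa'+\kappa^2)}{d\kappa}=2\tau+2\kappa+\frac{2u\kappa''}{\kappa'}.
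\]
At $R'=R_0(s')$, the logarithmic derivative of the integrand along $\partial_f+\partial_{s'}$ is $-\Xi$, where
\[
\Xi=(4\tau-2\sigma-2\kappa)(R')+\bar\Phi
\]
and $\bar\Phi$ is the mean of $\Phi$ with respect to $d\kappa$ between $\kappa(R')$ and $\kappa_f$. It suffices to show that $p\,\Xi\le1$. For this we prove that $\Xi\le1$ when $R'<R_0(f)$, and that $(1-R')\Xi\le1$ when $R'>R_0(f)$. In the second case $p\le1-R'$.

We first bound $\Phi$. On $[0.09,0.14]$, the function $\mathcal T-u/(0.19-R)$ increases in $u\le\bar u$. So
\[
\Phi\le2\kappa+0.044+3.28R-\frac{R^2+3.2R^3}{0.19-R}.
\]
The right side is concave. At $R=0.12$ its value is below $1.143$ and its slope lies in $[-0.2,0]$. So $\Phi\le1.15$ on this interval. On $[0.14,0.19)$, maximizing over $u$ gives
\[
\Phi\le2\kappa+1-\frac Rp\Big(\sqrt{3+\frac{4p}{0.19-R}}-2\Big).
\]
This is at most $1.08$ on $[0.14,0.15]$ and at most $0.9$ on $[0.15,0.19)$. Together with Lemma \ref{smallR}(b), these bounds give
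\[
\Phi\le\min\{0.044+2.766\kappa,\ 1.15\}.
\]

Let $R'\le0.09$ and $\kappa=\kappa(R')$. The last majorant increases, so $\bar\Phi$ is at most its mean over $[\kappa,0.6]$. By \eqref{varpi},
\[
\Xi\le1.238-0.651\kappa-\frac{(1.106-2.766\kappa)^2}{5.532\,(0.6-\kappa)}\le1.
\]
The last step follows from $0.4332-2.641\kappa+4.049\kappa^2>0$. For $R'\in[0.09,0.15]$, \eqref{varpi} gives $\Xi\le0.99$. For $R'\in[0.15,0.19]$, the table gives $4\tau-2\sigma-2\kappa\le0.013$. So $\Xi\le0.913$ in the first case, and $\Xi\le1.163<1/0.85$ in the second. For $R'\ge0.19$ only the second case contributes. There $\Xi\le4\tau-2\sigma-0.05$, which is at most $1.2$, $1.31$ and $1.44$ for $R'\le0.25$, $R'\le0.35$ and $R'\le1$ respectively. In each range $(1-R')\Xi<1$.
\end{proof}

\subsection{The algebraic inequality}

\begin{lem}\label{Dlemma}
Suppose that $\tr S=R$, $0\le\delta\le1$, $\beta^2\le R\delta$ and $0\le\kappa_f\le\frac35$. Then the quantity \eqref{calD} satisfies $\mathcal D\ge c_0a\delta$ for a constant $c_0>0$. For $R\le0.15$ it also satisfies $\mathcal D\ge\big(1-C(R+\kappa_f+\delta)\big)a\delta$.
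\end{lem}

\begin{proof}
Put $q=|\xi|^2=1-\delta$, so that $\beta^2\le\min\{R\delta,pq\}$. For $l\ge0$ let
\[
Q_l=|S-S_0|^2-a^2\delta^2-|S\xi|^2-l\delta X\cdot\n f,\qquad A=\frac{3a}4-\frac{lp}8,\qquad c_1=\frac43A^2+\frac{l^2p^2}6.
\]
Note that $X=(S-S_0)\n f-a\beta\xi$. Write
\[
S=S_0+\frac{l\delta}2\n f\otimes\n f-\frac\delta4\Big(a+\frac{lp}2\Big)g+S_1,
\]
so that $S_1$ is trace free. Then
\[
Q_l=|S_1|^2-\big|S_1\xi+(\tfrac12l\delta-\sigma)\beta\n f+A\delta\xi\big|^2-c_1\delta^2+al\delta\beta^2.
\]
Since $|S_1\xi|^2\le\frac34q|S_1|^2$, we get $Q_l\ge-\delta(c_1\delta+A^2q)+\Omega\beta^2$, where
\[
\Omega=al\delta-\frac4{1+3\delta}\Big(\frac{l\delta}2-\sigma\Big)\Big(\Big(\frac{lp}4+\frac{3a}2\Big)\delta-\sigma p\Big).
\]
The function $\Omega$ is concave in $\delta$. It equals $-4\sigma^2p$ at $\delta=0$, and $a(\frac l4+\frac{3\sigma}2)-p(\frac l2-\sigma)(\frac l4-\sigma)$ at $\delta=1$. The latter is nonnegative if $l\le4\sigma$, because $\sigma p\le a$. It is also nonnegative if $lp\le5a$ and $\sigma\ge0.09\,l$. In these cases
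\begin{equation}\label{Q}
Q_l\ge-\delta(c_1\delta+A^2q)-4\sigma^2pq\beta^2.
\end{equation}

\textbf{Case 1:} $R\le0.15$ or $\lambda\ge0$. By Lemma \ref{smallR}, $R\le0.2$ and $n\ge\lambda_++0.3$. Minimizing over $X$ gives
\[
2m|X|^2+X\cdot(\lambda Z+1.6\gamma\beta\xi)\ge-\frac{a\lambda^2}{4n}|Z|^2-1.6a\gamma\beta^2.
\]
The last term is absorbed by $0.16\gamma\beta^2$. We have $|Z|^2=\delta^2p+4\beta^2$. Together with \eqref{Q} for $l=0$, this proves the second assertion.

Moreover $|Z|^2\le(1+R)^2\delta$, $\sigma p\le a$ and $a,\sigma\le R/2$. Replacing $\kappa_f$ by $\frac35$, we get
\begin{equation}\label{case1}
\frac{\mathcal D}{a\delta}\ge0.4-0.975R-3R^2-(1+R)\lambda\Big(\frac{(1+R)\lambda}{4n}-y\Big).
\end{equation}
If $\lambda<0$, then $R\le0.15$, $|\lambda|\le0.3$, $y\le\frac14$ and $n\ge0.43$. The right side is then at least $0.03$. If $\lambda\ge0$, we use $n\le(\frac{37}7R-2\tau)/(R+R^2)$ and $\tau\ge R$. They give $(1+R)\lambda\le\frac{16}7+R^2$ and $\lambda/n\le(16+7R^2)/23$. So the last product in \eqref{case1} is at most $\max\{0,\,0.3976-1.7R\}$. The right side of \eqref{case1} is then at least $0.002$.

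\textbf{Case 2:} $R\ge0.15$ and $l:=-\lambda>0$. On an interval $[R',R'']$ between consecutive nodes, \eqref{lam} and monotonicity give
\[
l\le\frac12+\frac{2\tau(R'')-\sigma(R')-\kappa(R')}y,\qquad m\le\frac{0.3-\tau(R')+\sigma(R'')}{u(R')}.
\]
For $R\ge0.5$, \eqref{ode} and $\sigma\le0.1$ give $m\le p/(100u^2)$. Hence $\int_{1/2}^1m\le0.0365$. From the first table we obtain the bounds $l\le l^+$ and $\gamma\ge\gamma^-$ below. The last four columns are explained later.
{\small
\[
\begin{array}{c|cc|cccc}
R&l^+&\gamma^-&G\ge&c_1\le&A^2\le&c_2\le\\\hline
{[.4,1]}&.65&.69&&&&\\
{[.35,.4]}&.63&.67&.0483&.0339&.0045&.032\\
{[.3,.35]}&.615&.645&.0408&.0345&.0027&.029\\
{[.275,.3]}&.59&.63&.0383&.0325&.0015&.022\\
{[.25,.275]}&.57&.61&.0358&.0319&.0011&.021\\
{[.225,.25]}&.54&.58&.0337&.0302&.0007&.022\\
{[.2,.225]}&.49&.54&.0319&.0264&.0006&.026\\
{[.18,.2]}&.42&.49&.0308&.0205&.0005&.030\\
{[.15,.18]}&.35&.39&.0276&.0155&.0006&.046
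\end{array}
\]}
In every row $lp\le5a$ and $\sigma\ge0.09\,l$, so \eqref{Q} applies. Also $l_2:=l-0.8\gamma\le0.1$. Put $G=a(1-0.6p)-lup$. Then \eqref{calD} gives
\begin{align*}
\mathcal D\ge{}&Q_l+G\delta-\big(a(1.2+2\sigma)-\gamma(0.16+0.34R)\big)\beta^2\\
&+\big[(1-\gamma)|S\xi|^2+2m|X|^2-2l_2\beta S(\xi,\n f)\big].
\end{align*}

The square bracket is at least $-0.032p\beta^2$. If $l_2\ge0$, it is at least $-l_2^2p\beta^2/(1-\gamma)$, and $1-\gamma\ge0.1875+1.25l_2$. If $l_2<0$, then $|l_2|\le\min\{n,0.6\}$, and minimizing over $X$ bounds the bracket below by $-|l_2|(a-2u)\beta^2$. The function $a-2u$ decreases for $R\ge0.15$. It is at most $0.0373$ there, and it is negative for $R\ge0.3$. This proves the claim. Hence
\[
\mathcal D\ge\delta(G-c_1\delta-A^2q)-(c_2+0.04pq)\beta^2,
\]
where $c_2\ge0$ is any upper bound for $a(1.2+2\sigma)-\gamma^-(0.16+0.34R)+0.032p$.

For $\delta\le p$ we use $\beta^2\le R\delta$. The resulting bound for $\mathcal D/\delta$ is linear in $\delta$. For $\delta\ge p$ we use $(c_2+0.04pq)\beta^2\le(c_2+0.04pR)pq$. The resulting bound for $\mathcal D$ is concave in $\delta$. So it suffices to check $\delta=0,p,1$, that is,
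\begin{equation}\label{three}
G-A^2>R(c_2+0.04p),\qquad G-pc_1-RA^2>R(c_2+0.04pR),\qquad G>c_1.
\end{equation}
These conditions are concave in $l$, so we need only consider $l=0$ and $l=l^+$. All three follow from
\begin{equation}\label{one}
G-c_1>R(c_2+0.04p).
\end{equation}

For $R\ge0.4$, convexity gives $\frac13-0.4p\le u\le\frac13-0.388p$. So we may take $c_2+0.04p=0.1217-0.1134p$. For $l=0.65$ we get $G-c_1\ge0.2499-0.519p+0.239p^2$. Then \eqref{one} follows from $0.128-0.284p+0.125p^2>0$ on $[0,0.6]$. For $l=0$ we have $G-c_1\ge0.133R$, so \eqref{one} holds in every row.

It remains to treat $l=l^+$ for $R\le0.4$. There $\partial_RG\ge0.12+0.38R-0.4l^+p>0$, so we bound $G$ at the left endpoint. The functions $A\ge0$ and $a(1.2+2\sigma)-0.34\gamma^-R$ increase, so we bound them at the right endpoint. We bound $p$ at the left endpoint. This gives the last four columns of the table, and in each row they satisfy \eqref{three}. All the inequalities are strict on compact ranges, which gives $c_0>0$.
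\end{proof}

\end{document}
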